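\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\HN}{H_{\mathrm{Nor}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\MM}{MM}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
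\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{subsection}

\title[Modularity in arbitrary signature]{Modularity of arithmetic theta series in arbitrary signature:\\ absolute cohomology of the generic fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kudla's generating series of special cycles on unitary and orthogonal Shimura varieties are modular in Nori's motivic cohomology, and hence in absolute $\ell$-adic cohomology. There is no restriction on the totally real base field, the genus, or the number of indefinite places, and the unitary groups may have any signature. The proof rests on a \emph{splitting principle}: after the group is enlarged, the low-degree part of the Nori motive of the Shimura variety is a direct summand of the motive of a union of products of compact ball quotients. The conjecture in Chow groups remains open. Our theorem reduces it to the injectivity of a cycle class map.
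\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hirzebruch and Zagier discovered that the classes of modular curves on a Hilbert modular surface are the coefficients of a modular form. Kudla and Millson \cite{KM} extended this to the Betti cohomology of locally symmetric spaces for orthogonal and unitary groups. The theorem of Gross--Kohnen--Zagier on Heegner points showed that the phenomenon persists for invariants finer than Betti cohomology. Kudla conjectured that the generating series of special cycles on a Shimura variety, the \emph{arithmetic theta series}, is always modular with values in the Chow group.

The known cases of this conjecture are built up from special divisors. Most of the relevant Shimura varieties have none. On the Shimura variety of $U(p,q)$ the special cycles have codimension divisible by $q$, and over a totally real field the contributions of the indefinite places add up. In these situations the conjecture is open; see \cite{GT,Mad}.

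Over function fields this barrier was crossed by Feng--Yun--Zhang \cite{FYZ}. They proved modularity in the absolute $\ell$-adic cohomology of the generic fiber, for any number of legs, and asked how much of their approach survives over number fields. In this paper we prove the number field counterpart of their theorem. We do so in Nori's motivic cohomology, which maps to absolute $\ell$-adic cohomology for every $\ell$. Our method is unrelated to theirs.

\subsection{Formulation of the results}
Let $F$ be a totally real field. We treat two cases at once.
\begin{itemize}
\item In the \emph{unitary case}, $E/F$ is a CM extension and $V$ is a Hermitian space of dimension $n$ over $E$. Its signature $(p_v,q_v)$ at each real place $v$ is arbitrary. We put $d_v=q_v$.
\item In the \emph{orthogonal case}, $E=F$ and $V$ is a quadratic space whose signature at each $v$ is $(n,0)$ or $(n-2,2)$. We put $d_v=0$ or $d_v=1$ accordingly.
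\end{itemize}
Let $d=\sum_v d_v$, and fix a genus $m\geq 1$. The following objects are recalled in \S\ref{ss:conj} and \S\ref{ss:nori}.
\begin{itemize}
\item The connected Shimura varieties $X_\Gamma$ attached to $V$.
\item For a $\Gamma$-invariant Schwartz function $\varphi$ on $V(\A_f)^m$, the arithmetic theta series
\[
\Theta_V(\varphi)=\sum_{T\geq 0} Z(T,\varphi)\,\bq^T,\qquad Z(T,\varphi)\in \CH^{md}(X_\Gamma)\otimes\C .
\]
\item For a smooth variety $X$ over a number field $k$, the Nori motivic cohomology
\[
\HN^i(X,\Q(j))=\Hom_{D^b(\MM(k))}(\Q,R\Gamma(X)(j)[i]),
\]
where $\MM(k)$ is Nori's abelian category of mixed motives. It receives a cycle class map from $\CH^j(X)$ when $i=2j$.
\end{itemize}

\begin{thm}\label{thm:main}
For every $V$ as above and every $m\geq1$, the image of $\Theta_V$ in $\HN^{2md}(X_\Gamma,\Q(md))\otimes\C$ is modular of parallel weight $\frac12\dim_FV$ for the Weil representation, in the sense of Definition \ref{def:modular}.
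\end{thm}

\begin{cor}\label{cor:main}
Let $k$ be a number field over which $X_\Gamma$ and the classes $Z(T,\varphi)$ are defined, and put $c=md$.
\begin{enumerate}
\item For every prime $\ell$, the image of $\Theta_V(\varphi)$ in the continuous \'etale cohomology $H^{2c}_{\mathrm{cont}}(X_{\Gamma,k},\Q_\ell(c))\otimes_\Q\C$ is a modular form.
\item Suppose that $\varphi$ takes rational values, and let $R=\sum_T b_TZ(T,\varphi)$ be a finite sum with $b_T\in\Q$. Assume that $\sum_T b_Ta_T=0$ for every holomorphic modular form $\sum a_T\bq^T$ of weight $\frac12\dim_FV$ on the stabilizer of $\varphi$. Then $R$ is homologically trivial, and its complex and $\ell$-adic Abel--Jacobi invariants vanish rationally.
\item If $\CH^c(X_{\Gamma,k})$ injects into $\HN^{2c}(X_{\Gamma,k},\Q(c))$, then $\Theta_V(\varphi)$ is a modular form with values in the Chow group.
\end{enumerate}
\end{cor}

Part (1) is the analogue of the main theorem of \cite{FYZ}. The hypothesis of (3) holds if the continuous $\ell$-adic cycle class map is injective for one $\ell$. It also holds if the motivic $t$-structure exists in characteristic zero \cite{Tub}.

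\begin{remark}
We do not prove Kudla's conjecture in Chow groups, and we prove nothing about integral models. The only obstacle to running our argument in Chow groups is the Lefschetz-type statement isolated in Remark \ref{rem:chow}.
\end{remark}

\subsection{Comparison to earlier work}
The group $\HN^{2c}(X,\Q(c))$ is the abutment of a spectral sequence with terms $\Ext^a_{\MM(k)}(\Q,H^{2c-a}(X)(c))$. The term $a=0$ records Betti classes, and the term $a=1$ records Abel--Jacobi invariants. Theorem \ref{thm:main} concerns all values of $a$ simultaneously.

\subsubsection{The work of Kudla--Millson}
The differential forms of \cite{KM} exist in every signature. They give modularity in Betti cohomology, which is the level $a=0$.

\subsubsection{The case of special divisors}
For $d=1$, modularity in Chow groups goes back to Borcherds \cite{Bor}, Zhang \cite{Zha}, Yuan--Zhang--Zhang \cite{YZZ}, and Bruinier--Westerholt-Raum \cite{BR}. For unitary groups with $d=1$ it is now known over every CM field, by Liu \cite{Liu} and Raum \cite{Rau}. This last result is an input to our proof. For $m=1$ we need only \cite{Liu}.

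\subsubsection{Several indefinite places}
Kudla \cite{Kud} deduced the orthogonal case of the conjecture from the Bloch--Beilinson conjecture on Abel--Jacobi maps. He enlarges $V$ until the cohomology in degree $2c-1$ vanishes. Maeda \cite{Mae} has a conditional result of the same kind for unitary groups with all $q_v\leq 1$. Such vanishing controls the term $a=1$, but the terms with $a$ even remain. We need no vanishing theorem.

\subsubsection{Function fields}
The theorem of \cite{FYZ} was lifted to Chow groups by Feng--Khan \cite{FK}. Both proofs realize special cycles as Frobenius traces on moduli of vector bundles, and we know no substitute for this over number fields.

\subsection{Ingredients of the proof}

\subsubsection{The splitting principle}
A special cycle is locally the zero locus of sections of a vector bundle $\omega^\vee$ of rank $d$. Identities among Chern classes are usually checked after a pullback that splits the bundle into line bundles and is injective on cohomology. The flag bundle does not help here, because the divisors that it produces on the universal cover are not locally finite. We pull back instead to Shimura subvarieties that are products of $d$ ball quotients. On these the theta series factors as a product of series with $d=1$.

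Theorem \ref{thm:split} says that, after a positive definite space is added to $V$, finitely many such subvarieties detect absolute cohomology in any prescribed range of degrees.

\subsubsection{Restriction to Hecke translates}
The Betti part of Theorem \ref{thm:split} belongs to the theory of automorphic Lefschetz properties. We use Venkataramana's idea \cite{Ven} that the average of the Hecke translates of a subvariety is the class of its compact dual. Bergeron \cite{Ber} combined this idea with \cite{VZ} to study restriction to products of unitary groups, and Nair--Rai \cite{NR} treated non-compact quotients. We need a statement for all classes of low degree, primitive or not, on compact and non-compact varieties alike. We give a direct proof.

\subsubsection{The embedding trick}
To return to the original $V$ we divide by a classical theta series. This device is due to \cite{YZZ,Kud}; see also \cite{Mad}.

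\subsection{Organization of the paper}
In \S\ref{s:ansatz} we recall the conjecture, introduce ball decompositions, and carry out a model computation on the compact dual. Part 1 proves the splitting principle, in Betti cohomology in \S\ref{s:betti} and in absolute cohomology in \S\ref{s:abs}. Part 2 proves Theorem \ref{thm:main}.

\subsection{Notation}
Chow groups have rational coefficients. We regard $\Qbar$ as a subfield of $\C$. The word ``Hermitian'' includes the orthogonal case when it refers to a space over $E$.

\section{The ball decomposition ansatz}\label{s:ansatz}

\subsection{The modularity conjecture}\label{ss:conj}

\subsubsection{Shimura varieties}
Extend each real place $v$ to an embedding $E\to\C$. Let $V_v=V\otimes_{E,v}\C$, with the sesquilinear extension of the form.

In the unitary case, let $D_v$ be the set of negative definite $d_v$-planes in $V_v$. In the orthogonal case with $d_v=1$, let $D_v$ be one component of the set of negative lines that are isotropic for the bilinear extension of the form. If $d_v=0$, then $D_v$ is a point. Put $D=D(V)=\prod_vD_v$. Its compact dual $\check D$ is a product of Grassmannians or of quadrics. Let $\omega_v$ be the tautological bundle of rank $d_v$, and put
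\[
\omega=\bigoplus_v\omega_v,\qquad e=c_d(\omega^\vee).
\]

Let $G$ be $\Res_{F/\Q}\SU(V)$ or $\Res_{F/\Q}\mathrm{Spin}(V)$. For a neat congruence subgroup $\Gamma\subset G(\Q)$, the quotient $X_\Gamma=\Gamma\bs D$ is smooth and quasi-projective. These varieties, the bundles $\omega$, and the maps between them that occur below have canonical models over $\Qbar$; see \cite{Mil}. Identities of cycle classes may be checked over $\C$, since extension of scalars is injective on rational Chow groups. Every component of the usual Shimura variety of $V$ is finitely covered by some $X_\Gamma$, so nothing is lost by working with the $X_\Gamma$.

\subsubsection{Special cycles}
For $x\in V^m$, let $T(x)$ be its Gram matrix and $r(x)$ the dimension of its span. Call $x$ \emph{positive} if its span is totally positive definite. This is equivalent to the non-emptiness of
\[
D_x=\{z\in D: z_v\perp x\text{ for all }v\}.
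\]
For positive $x$, with stabilizer $\Gamma_x$, the map $\Gamma_x\bs D_x\to X_\Gamma$ is finite and unramified. Its normal bundle is $(\omega^\vee)^{\oplus r(x)}$. Let $Z(x)\in\CH^{md}(X_\Gamma)$ be the pushforward of $e^{m-r(x)}$. Put $Z(x)=0$ if $x$ is not positive.

Let $\cS(V)$ be the space of Schwartz functions on $V(\A_f)^m$. For $\varphi\in\cS(V)^\Gamma$, define the finite sum
\[
Z(T,\varphi)=\sum_{x\in\Gamma\bs V^m,\ T(x)=T}\varphi(x)Z(x).
\]
It is compatible with shrinking $\Gamma$. So for every $\varphi\in\cS(V)$ it defines an element of $\CH^{md}(V)\otimes\C$, where $\CH^{md}(V)=\varinjlim_\Gamma\CH^{md}(X_\Gamma)$.

\subsubsection{Modularity}
Let $\cH$ be the product over $v$ of the Hermitian (resp.\ Siegel) upper half spaces of genus $m$. Put $\bq^T=\exp(2\pi i\sum_v\tr(T_v\tau_v))$ for $\tau\in\cH$. For $g$ in $\SU(m,m)(F)$ (resp.\ $\mathrm{Sp}_{2m}(F)$), with lower blocks $g_{21}$ and $g_{22}$, put
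\[
J(g,\tau)=\prod_v\det(g_{21,v}\tau_v+g_{22,v}).
\]
Let $\cG=\SU(m,m)(F)$ in the unitary case. In the orthogonal case, let $\cG$ be the double cover of $\mathrm{Sp}_{2m}(F)$ given by the choice of a square root of $J$. Put $\kappa=\frac12\dim_FV$.

Let $\rho_V$ be the action of $\cG$ on $\cS(V)$ through the finite-adelic Weil representation for the standard additive character. No auxiliary character is needed, because a splitting of the metaplectic cover over the local groups $\SU(m,m)$ is unique. The action $\rho_V$ commutes with $G(\A_f)$, and $\rho_{V_1\oplus V_2}=\rho_{V_1}\otimes\rho_{V_2}$.

\begin{defn}\label{def:modular}
Let $\CH^{md}(V)\to A$ be a map of $\Q$-vector spaces. We say that $\Theta_V$ is \emph{modular in $A$} if the following holds for every $\C$-linear map $\lambda\colon A\otimes\C\to\C$ and every $\varphi\in\cS(V)$. The series $\lambda\Theta_V(\varphi)$ converges absolutely on $\cH$, and
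\begin{equation}\label{eq:law}
\lambda\Theta_V(\rho_V(g)\varphi)(g\tau)=J(g,\tau)^\kappa\,\lambda\Theta_V(\varphi)(\tau)\qquad\text{for all }g\in\cG .
\end{equation}
\end{defn}

In this case $\lambda\Theta_V(\varphi)$ lies in a finite-dimensional space of holomorphic modular forms that does not depend on $\lambda$. Hence, for each $\varphi$, the coefficients of $\Theta_V(\varphi)$ span a finite-dimensional subspace of $A\otimes\C$.

Kudla's conjecture says that $\Theta_V$ is modular in $\CH^{md}(V)$. For $d=0$ this is the classical transformation law of the theta series of a totally positive space. We use it freely.

\subsection{Ball decompositions}

\subsubsection{Restriction of scalars}\label{sss:res}
Let $F'/F$ be a finite totally real extension, and let $E'/F'$ be a CM extension containing $E$. Define $t\colon E'\to E$ to be $\Tr_{E'/E}$ in the unitary case and $\frac12\Tr_{E'/F}$ in the orthogonal case. For a Hermitian space $V'$ over $E'$, let $\Res V'$ be the $E$-vector space $V'$ with the form $t((x,y))$.

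Objects attached to $V'$ are marked with a prime. There is a diagonal embedding $\cH\subset\cH'$ and a compatible homomorphism $\cG\to\cG'$. Under these maps:
\begin{itemize}
\item $\bq^{T'}$ restricts to $\bq^{t(T')}$;
\item $(J')^{\kappa'}$ restricts to $J^\kappa$;
\item $\rho_{V'}$ restricts to $\rho_{\Res V'}$.
\end{itemize}
The last item is the usual seesaw compatibility. The two Heisenberg representations coincide, and the splitting is unique.

\begin{defn}
Suppose $d>0$ and $N\geq 2$. A \emph{ball decomposition of size $N$} is an orthogonal decomposition
\[
V=V_0\oplus\Res V_1'\oplus\dots\oplus\Res V_d'
\]
with the following properties. The space $V_0$ is totally positive, $F'\neq\Q$, and each $V'_a$ has signature $(N,1)$ at one real place of $F'$ and $(N+1,0)$ at the others.
\end{defn}

A ball decomposition gives a product of $d$ complex $N$-balls
\[
D'=\prod_aD(V'_a)\subset D .
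\]
Here $z_v$ is the direct sum of the $d_v$ negative lines lying above $v$. In the unitary case we choose the complex embeddings of $E'$ to extend those of $E$. In the orthogonal case we choose them so that $D'$ lands in the given component $D$. The compact dual of $D'$ is $\check D'=(\PP^N)^d\subset\check D$.

The group $H=\prod_a\Res_{F'/\Q}\SU(V'_a)$ is simply connected and embeds in $G$. It is anisotropic, because $F'\neq \Q$ forces each $V'_a$ to be definite at some place. For $\gamma\in G(\Q)$, choose a product of congruence subgroups $\Delta_\gamma\subset H(\Q)\cap\gamma^{-1}\Gamma\gamma$. Define
\begin{equation}\label{eq:iota}
\iota_\gamma\colon Y_\gamma=\Delta_\gamma\bs D'\longrightarrow X_\Gamma,\qquad z\mapsto\gamma z .
\end{equation}
Each $Y_\gamma$ is a product of $d$ smooth projective ball quotients.

\begin{lemma}\label{lem:exist}
If $d>0$ and $N\geq2$, there is a totally positive space $\Lambda$ such that $V\oplus\Lambda$ has a ball decomposition of size $N$.
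\end{lemma}

\begin{proof}
Choose $F'\neq\Q$ and $E'$. For each $v$, take $d_v$ spaces $\langle1,\dots,1,b\rangle$ of dimension $N+1$ over $E'$, where $b\in F'$ is negative at one place above $v$ and positive at all others. Let $W$ be the sum of all their restrictions of scalars. Then $W$ and $V$ have the same negative index at every $v$.

For $\Lambda$ of large dimension, $W$ embeds in $V\oplus\Lambda$ at every real place. It also embeds at every finite place, since the codimension is at least $3$. By the Hasse principle it embeds globally. Its orthogonal complement is totally positive.
\end{proof}

\subsection{The case of ball quotients}
We use the following known result.

\begin{thm}[Liu, Raum]\label{thm:ball}
Let $V'$ be a Hermitian space for a CM extension $E'/F'$ with $F'\neq\Q$. Suppose that it has signature $(N,1)$ at one real place and is positive definite at the others. Then $\Theta_{V'}$ is modular in $\CH^m(V')$ for $1\leq m\leq N$.
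\end{thm}

Liu \cite[Theorem 3.5]{Liu} proves automorphy whenever the series converges, and he proves convergence for $m=1$. Convergence for all $m$ is \cite[Theorem A]{Rau}; see also \cite[Corollary B]{Rau}. We have restricted their statement to one connected component.

\subsection{The case of the compact dual}
The next computation is a model for the splitting principle, and \S\ref{s:betti} will reduce to it. Fix a ball decomposition of size $N$, and let $\eta\in H^*(\check D,\C)$ be the class of $\check D'$.

For each $v$ with $d_v>0$, let $V_v^0\subset V_v$ be a subspace of codimension $k_v$. In the orthogonal case we require it to be non-degenerate for the bilinear form. Put
\[
\check D^0=\{z\in\check D: z_v\subset V^0_v\text{ for all }v\},\qquad R=\sum_vk_vd_v .
\]

\begin{lemma}\label{lem:dual}
If $j+R<N$, then multiplication by $\eta|_{\check D^0}$ is injective on $H^j(\check D^0,\C)$.
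\end{lemma}

\begin{proof}
The variety $\check D^0$ is a product of Grassmannians, or of quadrics of dimension at least $2N-R>j$. So $H^j(\check D^0,\C)$ is spanned by polynomials in the Chern classes of the $\omega_v^\vee$. Moreover, $\check D^0$ is cut out transversally by $k_v$ sections of each $\omega_v^\vee$. Its class is therefore $\prod_vc_{d_v}(\omega_v^\vee)^{k_v}$.

Write
\[
H^*(\check D',\C)=\C[h_1,\dots,h_d]/(h_1^{N+1},\dots,h_d^{N+1}).
\]
On $\check D'$, the Chern classes of $\omega_v^\vee$ are the elementary symmetric functions of the $d_v$ variables belonging to $v$. Hence every class invariant under $\mathfrak S=\prod_vS_{d_v}$ is a restriction from $\check D$.

Let $0\neq a\in H^j(\check D^0,\C)$. Represent $a$ by a non-zero polynomial $\tilde a$ in the Chern classes. The restriction of $\tilde a\cdot[\check D^0]$ to $\check D'$ is given by a non-zero $\mathfrak S$-invariant polynomial of degree $j/2+R<N$. So this restriction is non-zero.

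The Poincar\'e pairing on $\check D'$ is $\mathfrak S$-invariant, so it is non-degenerate on $\mathfrak S$-invariants. There is therefore $b\in H^*(\check D,\C)$ with
\[
0\neq\int_{\check D'}\tilde a\,[\check D^0]\,b=\int_{\check D}\tilde a\,[\check D^0]\,\eta\, b=\int_{\check D^0}a\,\eta\, b .\qedhere
\]
\end{proof}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
\begin{enumerate}
\item Replace $V$ by $V\oplus\Lambda$, so that it has a ball decomposition of size $N>2md$.
\item Show that finitely many of the maps $\iota_\gamma$ are jointly injective on Betti cohomology in degrees less than $N$ (\S\ref{s:betti}).
\item Deduce the same for absolute cohomology (\S\ref{s:abs}).
\item Show that each $\iota_\gamma^*\Theta_V$ is modular in the Chow group (\S\ref{s:pull}).
\item Remove $\Lambda$ (\S\ref{s:proof}).
\end{enumerate}

\part{The splitting principle}

Throughout this part, $V$ has a ball decomposition of size $N$, and $X=X_\Gamma$.

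\section{Restriction in Betti cohomology}\label{s:betti}

Fix a point $o\in D'$. Let $K\subset G(\R)$ be its stabilizer, and let $\mathfrak g=\mathfrak k\oplus\fp$ be the complexified Cartan decomposition. The algebra $(\wedge^*\fp^*)^K$ is identified both with $H^*(\check D,\C)$ and with the algebra of invariant forms on $D$. In this way we regard $\eta$ as a form on $X$.

\subsection{Square-integrable forms}

\begin{lemma}\label{lem:L2}
For $i<N$, every class in $H^i(X,\C)$ is represented by a square-integrable harmonic form.
\end{lemma}

\begin{proof}
This is Hodge theory if $X$ is compact. Otherwise $V$ is isotropic. The boundary of the Baily--Borel compactification $X^*$ then has codimension at least $n-1$ in the unitary case and at least $n-3$ in the orthogonal case. We have $n\geq N+1$ and $n\geq 2N+2$ respectively, so the codimension is at least $N$.

Hence $IH^i(X^*)\to H^i(X)$ is an isomorphism for $i<N$. By the theorem of Looijenga \cite{Loo} and Saper--Stern \cite{SS}, the complex of $L^2$-forms computes $IH^*(X^*)$. Being finite-dimensional, the $L^2$-cohomology is represented by harmonic forms.
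\end{proof}

By Matsushima's formula, in the form given by Borel--Garland \cite{BG}, the space of square-integrable harmonic $i$-forms is
\begin{equation}\label{eq:mats}
\bigoplus_\pi\Hom_K(\wedge^i\fp,\pi)\otimes\Hom_{G(\R)}\bigl(\pi,L^2(\Gamma\bs G(\R))\bigr).
\end{equation}
Here $\pi$ runs over the irreducible unitary representations with non-zero $(\mathfrak g,K)$-cohomology. The wedge product with $\eta$ acts on the first factor. In particular, it preserves square-integrable harmonic forms.

\subsection{Multiplication by $\eta$}
We recall what we need from Vogan--Zuckerman \cite[\S\S2--4]{VZ}. Each $\pi$ in \eqref{eq:mats} is a module $A_{\mathfrak q}$. Here $\mathfrak q=\fl\oplus\fu$ is attached to an element $\xi\in\sqrt{-1}\,\mathrm{Lie}(K)$: the subalgebra $\fl$ is the kernel of $\mathrm{ad}\,\xi$, and $\fu$ is the sum of its positive eigenspaces.

Exactly one $K$-type $\mu$ occurs in both $\wedge^*\fp$ and $A_{\mathfrak q}$, and it occurs once in $A_{\mathfrak q}$. Its top $\xi$-eigenspace is a line, on which $\fl\cap\mathfrak k$ acts as it does on $\wedge^R(\fu\cap\fp)$, where $R=\dim(\fu\cap\fp)$.

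\begin{prop}\label{prop:eta}
If $\alpha$ is a non-zero square-integrable harmonic form of degree $i<N$, then $\alpha\wedge\eta\neq0$.
\end{prop}

\begin{proof}
By \eqref{eq:mats}, it suffices to show that $f\wedge\eta\neq0$ for each non-zero $f\in\Hom_K(\wedge^i\fp,\mu)$, with $\mu$ as above.

\emph{Step 1: passage to the Levi subalgebra.} Let $u$ generate $\wedge^R(\fu\cap\fp)$, and let $w$ generate the top $\xi$-eigenspace of $\mu$. The eigenspace of $\wedge^*\fp$ with the same eigenvalue as $w$ is $u\wedge\wedge^*(\fl\cap\fp)$. Since $f$ is surjective, we get $i\geq R$. Moreover, the formula
\[
f(u\wedge y)=a(y)\,w\qquad\bigl(y\in\wedge^{i-R}(\fl\cap\fp)\bigr)
\]
defines a non-zero $(\fl\cap\mathfrak k)$-invariant functional $a$. So $a$ is a non-zero class in $H^{i-R}(\check D_\fl,\C)$, where $\check D_\fl\subset\check D$ is the compact symmetric subspace with tangent space $\fl\cap\fp$.

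The form $\eta$ is $K$-invariant, so it kills every wedge of $\xi$-eigenvectors of positive total weight. Therefore
\[
(f\wedge\eta)(u\wedge y)=(a\wedge\eta|_{\fl\cap\fp})(y)\,w\qquad\bigl(y\in\wedge^*(\fl\cap\fp)\bigr).
\]
It remains to show that $a\cdot\eta|_{\check D_\fl}\neq0$.

\emph{Step 2: the possible Levi subalgebras.} Write $R=\sum_vR_v$, so that $R_v\leq i<N$. Fix $v$ with $d_v>0$.

In the unitary case, let $\xi_v$ have eigenvalues $x_1,\dots,x_{p_v}$ on the positive part of $V_v$, and $s_1,\dots,s_{q_v}$ on the negative part. Then
\[
R_v=\#\{(b,c):x_b\neq s_c\}.
\]
If the $s_c$ were not all equal, every $b$ would contribute, and $R_v\geq p_v\geq N$. So they have a common value $s$. Let $V_v^0$ be the $s$-eigenspace of $\xi_v$.

In the orthogonal case, $\xi_v$ has eigenvalues $\pm s$ on the negative plane. On the positive part it has eigenvalues $\pm x_b$ for $1\leq b\leq\lfloor(n-2)/2\rfloor$, and also $0$ if $n$ is odd. Its eigenvalues on $\fp$ include the numbers $\pm s\pm x_b$. If $s\neq0$, every $b$ contributes, and $R_v\geq\lfloor(n-2)/2\rfloor\geq N$. So $s=0$. Let $V_v^0=\ker\xi_v$, which is non-degenerate.

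In both cases $R_v=k_vd_v$, where $k_v$ is the codimension of $V_v^0$, and $\check D_\fl=\check D^0$. Lemma \ref{lem:dual} applies with $j=i-R$ and finishes the proof.
\end{proof}

\subsection{Averaging over Hecke translates}

\begin{lemma}\label{lem:avg}
Let $\Phi$ be a smooth vector of $L^1(\Gamma\bs G(\R))$. Suppose that
\[
\int_{\Delta_\gamma\bs H(\R)}\Phi(\gamma h)\,dh=0\qquad\text{for all }\gamma\in G(\Q).
\]
Then $\int_{\Gamma\bs G(\R)}\Phi=0$.
\end{lemma}

\begin{proof}
Give $[G]=G(\Q)\bs G(\A)$ and the compact space $[H]=H(\Q)\bs H(\A)$ their invariant probability measures. Strong approximation holds for $G$ and for $H$. Write $\Gamma=G(\Q)\cap K_f$, and regard $\Phi$ as a function on $[G]/K_f=\Gamma\bs G(\R)$.

Any $g\in G(\A_f)$ lies in $\gamma^{-1}K_f$ for some $\gamma\in G(\Q)$. The right translate $g\Phi$ then restricts to $h\mapsto\Phi(\gamma h)$ on $H(\R)$. So the hypothesis says that
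\begin{equation}\label{eq:period}
\int_{[H]}g\Phi=0\qquad\text{for all }g\in G(\A_f).
\end{equation}

The group $G(\A_f)$ acts ergodically on $[G]$, because $G(\Q)$ is dense in $G(\R)$. It follows that the mean of any $\Psi\in L^1([G],\C^s)$ lies in the closed convex hull of the $G(\A_f)$-translates of $\Psi$. Indeed, for $\Psi\in L^2$ the element of least norm in the $L^2$-closed convex hull is invariant, hence constant. The general case follows by approximation.

Apply this to $\Psi=(U\Phi)_U$, where $U$ runs over the monomials of degree at most $\dim G(\R)+1$ in a basis of $\mathfrak g$. The mean of $U\Phi$ is zero unless $U=1$. We obtain convex combinations $\Phi_\nu$ of translates of $\Phi$ that converge to the constant $\int\Phi$ in $L^1$, together with all these derivatives.

Averaging over $K_f$ preserves these properties, so we may assume that each $\Phi_\nu$ is a function on $\Gamma\bs G(\R)$. By the Sobolev embedding theorem, the convergence is uniform on compact sets. The image of $[H]$ is compact. Hence \eqref{eq:period} gives
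\[
\int\Phi=\lim_\nu\int_{[H]}\Phi_\nu=0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:betti}
There is a finite set $\Sigma\subset G(\Q)$ such that
\[
H^i(X,\Q)\longrightarrow\bigoplus_{\gamma\in\Sigma}H^i(Y_\gamma,\Q)
\]
is injective for all $i<N$.
\end{prop}

\begin{proof}
The cohomology of $X$ is finite-dimensional. So by Lemma \ref{lem:L2} it suffices to prove the following: a square-integrable harmonic form $\alpha$ of degree $i<N$ vanishes if $\iota_\gamma^*\alpha$ is exact for every $\gamma$. Suppose that $\alpha\neq0$.

Let $\delta\in\wedge^{2dN}\fp$ be the oriented unit volume element of $T_oD'$, and put $\delta_K=\int_Kk\delta\,dk$. Define an invariant form $\eta_0$ by
\[
\sigma\wedge\eta_0=\sigma(\delta_K)\,\mathrm{vol}\qquad\text{for all }\sigma\in\wedge^{2dN}\fp^* .
\]
If $\sigma$ is $K$-invariant, then $\sigma(\delta_K)=\sigma(\delta)$ is a fixed non-zero multiple of $\int_{\check D'}\sigma$. By Poincar\'e duality on $\check D$, the form $\eta_0$ is a non-zero multiple of $\eta$.

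By Proposition \ref{prop:eta}, the harmonic form $\alpha\wedge\eta_0$ is non-zero. Put $\beta=*\overline{\alpha\wedge\eta_0}$. This is a square-integrable harmonic form of degree $2dN-i$. It is closed, since $X$ is complete. Define a function on $\Gamma\bs G(\R)$ by
\[
\Phi(g)=(\alpha\wedge\beta)(g_*\delta).
\]
By \eqref{eq:mats}, $\Phi$ is a finite sum of products of two smooth vectors of $L^2$. So it is a smooth vector of $L^1$. Integrating first over $K$, we find that $\int\Phi$ is a non-zero multiple of
\[
\int_X\alpha\wedge\beta\wedge\eta_0=\|\alpha\wedge\eta_0\|^2\neq0 .
\]

On the other hand, $\int_{\Delta_\gamma\bs H(\R)}\Phi(\gamma h)\,dh$ is a multiple of $\int_{Y_\gamma}\iota_\gamma^*\alpha\wedge\iota_\gamma^*\beta$. This vanishes by Stokes' theorem, since $Y_\gamma$ is compact. We have contradicted Lemma \ref{lem:avg}.
\end{proof}

\section{Restriction in absolute cohomology}\label{s:abs}

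\subsection{Recollections on Nori motives}\label{ss:nori}
We refer to \cite{HM,CG,Tub} for the following facts. Let $k\subset\C$ be a number field.
\begin{enumerate}
\item The category $\MM(k)$ is Tannakian over $\Q$. Its Betti realization is faithful and exact, and it factors through mixed Hodge structures.
\item There is a tensor functor from Voevodsky's geometric motives to $D^b(\MM(k))$. It attaches to a smooth variety $X$ a complex $R\Gamma(X)$ with a cup product. The cohomology objects $H^b(X)$ of this complex realize to $H^b(X(\C),\Q)$.
\item This functor induces cycle class maps $\CH^c(X)\to\HN^{2c}(X,\Q(c))$ that commute with pullback. The cycle class maps to continuous \'etale cohomology \cite{Jan} and to absolute Hodge cohomology factor through them.
\item The groups $\HN^i(X,\Q(j))$ do not change if $X$ is regarded as a variety over a smaller number field. They have transfers, so pullback along a finite \'etale cover is injective.
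\end{enumerate}
For $X$ over $\Qbar$, we define $\HN^i(X,\Q(j))$ as the colimit over the models of $X$ over number fields. By (4), the transition maps are injective.

\subsection{The splitting principle}

\begin{thm}\label{thm:split}
Suppose that $V$ has a ball decomposition of size $N$, and let $X=X_\Gamma$. There is a finite set $\Sigma\subset G(\Q)$ with the following property. Put $Y=\coprod_{\gamma\in\Sigma}Y_\gamma$. Then, over any sufficiently large number field, the restriction map
\[
\tau_{<N}R\Gamma(X)\longrightarrow R\Gamma(Y)
\]
has a left inverse. Consequently $\HN^i(X,\Q(j))\to\HN^i(Y,\Q(j))$ is injective for all $i<N$ and all $j$.
\end{thm}

\begin{proof}
Take $\Sigma$ as in Proposition \ref{prop:betti}. Choose a number field $k$ over which the maps $\iota_\gamma$, for $\gamma\in\Sigma$, are defined. Choose also an ample line bundle on $Y$ over $k$.

Its class gives a map $R\Gamma(Y)\to R\Gamma(Y)(1)[2]$. This map satisfies hard Lefschetz in $\MM(k)$, because the Betti realization is faithful and exact. By Deligne's criterion \cite{Del}, there is an isomorphism
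\[
R\Gamma(Y)\cong\bigoplus_bH^b(Y)[-b]
\]
inducing the identity on cohomology.

The Lefschetz decomposition, the cup product, and the trace are all defined in $\MM(k)$. Hence so is the usual polarization $H^b(Y)\otimes H^b(Y)\to\Q(-b)$.

Let $b<N$. By Proposition \ref{prop:betti}, $H^b(X)$ is a subobject of $H^b(Y)$. Its realization is a sub-Hodge structure, so the polarization is non-degenerate on it. The orthogonal projection is therefore a retraction $H^b(Y)\to H^b(X)$ in $\MM(k)$.

With these retractions, the composite
\[
\tau_{<N}R\Gamma(X)\to R\Gamma(Y)\cong\bigoplus_bH^b(Y)[-b]\to\bigoplus_{b<N}H^b(X)[-b]
\]
is an isomorphism on cohomology. So it is an isomorphism, which proves the first assertion.

For $i<N$, we have $\HN^i(X,\Q(j))=\Hom(\Q,(\tau_{<N}R\Gamma(X))(j)[i])$. This gives injectivity over $k$ and over every finite extension of $k$, hence also in the colimit.
\end{proof}

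\part{Modularity}

\section{Modularity on products of ball quotients}\label{s:pull}

\subsection{The pullback formula}
Let $V=V_0\oplus\dots\oplus V_s$ be an orthogonal decomposition. Suppose that, for each $a$, either $V_a=\Res V_a'$ with trace map $t_a$, or $V_a=V'_a$ and $t_a$ is the identity. Suppose also that $D'=\prod_aD(V'_a)\subset D(V)$.

Let $\Delta=\prod_a\Delta_a$ be a product of neat congruence subgroups that maps into $\Gamma$. Let $\iota\colon Y=\Delta\bs D'\to X_\Gamma$ be the resulting map. Formulas of the following type appear in \cite{YZZ,Kud,Mad}. We include the proof in order to cover restriction of scalars.

\begin{prop}\label{prop:pull}
Let $\varphi=\bigotimes_a\varphi_a$ be $\Gamma$-invariant, with each $\varphi_a$ invariant under $\Delta_a$. Then, in $\CH^{md}(Y)\otimes\C$,
\[
\iota^*Z(T,\varphi)=\sum_{\sum_at_a(T_a)=T}Z(T_0,\varphi_0)\times\dots\times Z(T_s,\varphi_s).
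\]
That is, $\iota^*\Theta_V(\varphi)$ is the exterior product of the series $\Theta_{V'_a}(\varphi_a)|_{\cH}$.
\end{prop}

\begin{proof}
The sum is finite, because the $T_a$ that contribute are totally semi-definite, lie in fixed lattices, and have bounded trace. Write $\omega_a$ and $e_a$ for the objects attached to $V'_a$. Then $\iota^*\omega=\bigoplus_a\omega_a$ and $\iota^*e=\prod_ae_a$.

Let $x\in V^m$ be positive, and put $r=r(x)$. The fiber product of $Y$ and $\Gamma_x\bs D_x$ over $X_\Gamma$ is
\[
\coprod_{y\in\Delta\bs\Gamma x}\Delta_y\bs(D'\cap D_y).
\]
Write $y=(y_a)$. The submanifold $D_y$ is the zero scheme of the section of $(\omega^\vee)^{\oplus m}$ defined by $y$. On $D'$, this section is the direct sum of the sections defined by the $y_a$. So, scheme-theoretically,
\[
D'\cap D_y=\prod_aD(V'_a)_{y_a}.
\]
This intersection is smooth. It is non-empty exactly when every $y_a$ is positive in $V'_a$.

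Suppose that this is so, and let $r_a\leq r$ be the dimension of the span of $y_a$ in $V'_a$. The normal bundle of the intersection in $Y$ is $\bigoplus_a(\omega_a^\vee)^{\oplus r_a}$. The excess bundle therefore has class $\sum_a(r-r_a)[\omega_a^\vee]$ in $K_0$, and top Chern class $\prod_ae_a^{r-r_a}$.

Apply the excess intersection formula \cite[Theorem 6.3]{Ful} to the diagonal of $X_\Gamma$. The contribution of $y$ to $\iota^*Z(x)$ is the pushforward of
\[
\prod_ae_a^{r-r_a}\cdot\iota^*e^{m-r}=\prod_ae_a^{m-r_a}.
\]
This pushforward is $Z(y_0)\times\dots\times Z(y_s)$. Now sum over $x$, with weights $\varphi(x)$. Every $y$ with all $y_a$ positive is itself positive, so it occurs. Since $T(y)=\sum_at_a(T(y_a))$, the formula follows.
\end{proof}

\subsection{Modularity after restriction}

\begin{cor}\label{cor:restr}
Suppose that $V$ has a ball decomposition of size $N\geq m$. For every $\gamma\in G(\Q)$, the series $\Theta_V$ is modular in $\varinjlim_\Delta\CH^{md}(\Delta\bs D')$, where the map from $\CH^{md}(V)$ is $\iota_\gamma^*$.
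\end{cor}

\begin{proof}
We have $\iota_\gamma^*Z(T,\varphi)=\iota_1^*Z(T,\varphi\circ\gamma)$, and $\varphi\mapsto\varphi\circ\gamma$ commutes with $\rho_V$. So we may assume that $\gamma=1$. By linearity we may assume that $\varphi=\bigotimes_a\varphi_a$.

By Proposition \ref{prop:pull}, $\iota_1^*\Theta_V(\varphi)$ is the product of the classical theta series $\Theta_{V_0}(\varphi_0)$ and the series $\Theta_{V'_a}(\varphi_a)|_\cH$ for $1\leq a\leq d$. By Theorem \ref{thm:ball}, each of these is an absolutely convergent series with values in a finite-dimensional space. By \S\ref{sss:res}, each satisfies \eqref{eq:law} for the corresponding summand of $V$. Weights add and Weil representations multiply, so the product satisfies \eqref{eq:law} for $V$.
\end{proof}

\section{Proof of the modularity theorem}\label{s:proof}

Put $A(V)=\varinjlim_\Gamma\HN^{2md}(X_\Gamma,\Q(md))$. The transition maps are injective, and Theorem \ref{thm:main} says that $\Theta_V$ is modular in $A(V)$.

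\subsection{Division by theta series}

\begin{lemma}\label{lem:divide}
Let $\Lambda$ be totally positive. If $\Theta_{V\oplus\Lambda}$ is modular in $A(V\oplus\Lambda)$, then $\Theta_V$ is modular in $A(V)$.
\end{lemma}

\begin{proof}
Fix $\lambda\colon A(V)\otimes\C\to\C$ and $\varphi\in\cS(V)$. Consider the formal series $f=\lambda\Theta_V(\varphi)$. For $\varphi_0\in\cS(\Lambda)$, Proposition \ref{prop:pull} gives
\begin{equation}\label{eq:prod}
f\cdot\Theta_\Lambda(\varphi_0)=\lambda\iota^*\Theta_{V\oplus\Lambda}(\varphi\otimes\varphi_0).
\end{equation}
The right side converges by hypothesis.

Choose a lattice $L\subset\Lambda$. For an integer $\nu\geq1$, let $\theta_\nu$ be the theta series of $(\nu L)^m$. Then $\theta_\nu(\tau)=\theta_1(\nu^2\tau)$, so $\theta_\nu\to1$ locally uniformly on $\cH$. By \eqref{eq:prod}, the series $f_\nu=f\theta_\nu$ are holomorphic functions, and $f_\nu\theta_{\nu'}=f_{\nu'}\theta_\nu$. Hence the quotients $f_\nu/\theta_\nu$ glue to a holomorphic function $h$ on $\cH$. Moreover, $f_\nu\to h$ locally uniformly.

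All these functions are periodic under one lattice, so the Fourier coefficients of $f_\nu$ converge to those of $h$. Now $f$ is supported on semi-definite matrices, and the non-constant terms of $\theta_\nu$ have total trace at least a positive constant times $\nu^2$. So, for fixed $T$ and large $\nu$, the series $f_\nu$ and $f$ have the same coefficient at $T$. Therefore $f$ is the Fourier expansion of $h$. In particular it converges absolutely.

Finally, apply \eqref{eq:law} for $V\oplus\Lambda$ to \eqref{eq:prod}, with $\Theta_\Lambda(\varphi_0)=\theta_1$. Cancelling the law \eqref{eq:law} for $\Lambda$ gives \eqref{eq:law} for $V$ wherever $\theta_1\neq0$. By continuity it holds everywhere.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $d=0$ is classical, so let $d>0$. By Lemmas \ref{lem:exist} and \ref{lem:divide}, we may assume that $V$ has a ball decomposition of size $N>2md$.

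Let $\varphi\in\cS(V)$, and choose $\Gamma$ fixing $\varphi$. Then $\Gamma$ also fixes $\rho_V(g)\varphi$ for all $g\in\cG$. By Theorem \ref{thm:split} and \S\ref{ss:nori}(4), the map
\[
\HN^{2md}(X_\Gamma,\Q(md))\xrightarrow{\ (\iota_\gamma^*)\ }\bigoplus_{\gamma\in\Sigma}\varinjlim_\Delta\HN^{2md}(\Delta\bs D',\Q(md))
\]
is injective. So every functional $\lambda$ on the complexified source can be written as $\sum_{\gamma\in\Sigma}\lambda_\gamma\circ\iota_\gamma^*$.

The cycle class map commutes with pullback. By Corollary \ref{cor:restr}, each $\lambda_\gamma\iota_\gamma^*\Theta_V(\varphi)$ converges absolutely and satisfies \eqref{eq:law}. The same is then true of their finite sum $\lambda\Theta_V(\varphi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The group $\HN^{2c}(X_{\Gamma,k},\Q(c))$ injects into $A(V)$. So $\Theta_V(\varphi)$ is a modular form with values in its complexification. This gives (3), and (1) follows from \S\ref{ss:nori}(3).

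In (2), every functional on $\HN^{2c}(X_{\Gamma,k},\Q(c))$ kills the class of $R$. So this class is zero. Its images in continuous \'etale cohomology and in absolute Hodge cohomology then vanish. These images determine the cohomology class and the Abel--Jacobi invariants of $R$.
\end{proof}

\begin{remark}\label{rem:chow}
Everything in Part 2 is valid in Chow groups, except for the appeal to Theorem \ref{thm:split}. Kudla's conjecture in all signatures would therefore follow from the injectivity of
\[
\CH^c(X_\Gamma)\longrightarrow\bigoplus_{\gamma\in\Sigma}\CH^c(Y_\gamma)
\]
for some finite $\Sigma$, whenever $N$ is large compared with $c$. Theorem \ref{thm:split} shows that this injectivity is predicted by the conjectural theory of mixed motives. We have not been able to prove it.
\end{remark}

\begin{thebibliography}{YZZ}

\bibitem[Ber]{Ber} N. Bergeron, \emph{Restriction de la cohomologie d'une vari\'et\'e de Shimura \`a ses sous-vari\'et\'es}, Transform. Groups 14 (2009).

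\bibitem[Bor]{Bor} R. Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999).

\bibitem[BG]{BG} A. Borel and H. Garland, \emph{Laplacian and the discrete spectrum of an arithmetic group}, Amer. J. Math. 105 (1983).

\bibitem[BR]{BR} J. H. Bruinier and M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).

\bibitem[CG]{CG} U. Choudhury and M. Gallauer, \emph{An isomorphism of motivic Galois groups}, Adv. Math. 313 (2017).

\bibitem[Del]{Del} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[FK]{FK} T. Feng and A. Khan, \emph{Modularity of higher theta series II: Chow group of the generic fiber}, arXiv:2403.19711.

\bibitem[FYZ]{FYZ} T. Feng, Z. Yun, and W. Zhang, \emph{Modularity of higher theta series I: cohomology of the generic fiber}, arXiv preprint, 2023.

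\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[GT]{GT} F. Greer and S. Tayou, \emph{Modularity of special cycles on Shimura varieties: a survey}, arXiv:2603.01251.

\bibitem[HM]{HM} A. Huber and S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.

\bibitem[Jan]{Jan} U. Jannsen, \emph{Continuous \'etale cohomology}, Math. Ann. 280 (1988).

\bibitem[Kud]{Kud} S. Kudla, \emph{Remarks on generating series for special cycles on orthogonal Shimura varieties}, Algebra Number Theory 15 (2021); arXiv:1908.08390.

\bibitem[KM]{KM} S. Kudla and J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).

\bibitem[Liu]{Liu} Y. Liu, \emph{Arithmetic theta lifting and $L$-derivatives for unitary groups, I}, Algebra Number Theory 5 (2011).

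\bibitem[Loo]{Loo} E. Looijenga, \emph{$L^2$-cohomology of locally symmetric varieties}, Compositio Math. 67 (1988).

\bibitem[Mad]{Mad} K. Madapusi, \emph{Derived special cycles on Shimura varieties}, arXiv:2212.12849.

\bibitem[Mae]{Mae} Y. Maeda, \emph{Modularity of special cycles on unitary Shimura varieties over CM-fields}, arXiv:2101.09232.

\bibitem[Mil]{Mil} J. S. Milne, \emph{Automorphic vector bundles on connected Shimura varieties}, Invent. Math. 92 (1988).

\bibitem[NR]{NR} A. Nair and A. Rai, \emph{Automorphic Lefschetz properties for noncompact arithmetic manifolds}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[Rau]{Rau} M. Raum, \emph{The geometric unitary Kudla conjecture}, arXiv:2603.04282.

\bibitem[SS]{SS} L. Saper and M. Stern, \emph{$L_2$-cohomology of arithmetic varieties}, Ann. of Math. 132 (1990).

\bibitem[Tub]{Tub} S. Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.

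\bibitem[Ven]{Ven} T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. 125 (2001).

\bibitem[VZ]{VZ} D. Vogan and G. Zuckerman, \emph{Unitary representations with non-zero cohomology}, Compositio Math. 53 (1984).

\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang, and W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compositio Math. 145 (2009).

\bibitem[Zha]{Zha} W. Zhang, \emph{Modularity of generating functions of special cycles on Shimura varieties}, Ph.D. thesis, Columbia University, 2009.

\end{thebibliography}

\end{document}
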